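\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\W}{\mathbb{W}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\HH}{\widehat{H}}
\newcommand{\Gb}{\overline{G}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[The $E_2$-page, periodicity, and the gap]{Higher real $K$-theories at odd primes: the $E_2$-page, periodicity, and the gap theorem for $E_6^{hC_9}$}
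\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Belmont and Ray computed $H^{>0}(C_9;\pi_*E_6)$ from a conjectural description of the group action. We prove such a description for every finite subgroup $G$ of the Morava stabilizer group, at every odd prime and height, and compute the Tate cohomology ring for every cyclic $p$-subgroup. We determine all differentials for $G=C_p$, and show that $E_h^{hG}$ is $2p^{h/(p-1)}|G|$-periodic when $p$ divides $|G|$. At the prime $3$ we show that $\pi_{-2}E_6^{hC_9}$ is torsion-free. This proves the periodicity conjecture of Hill, Hopkins, and Ravenel and the corrected form of their gap conjecture.
\end{abstract}
\maketitle

\section*{Introduction}

For an odd prime $p$, the Kervaire invariant problem asks which of the classes $b_j$ on the $2$-line of the Adams spectral sequence survive. Ravenel \cite{Ra78} answered this for $p\geq5$ using a subgroup of order $p$ in a Morava stabilizer group. For $p=3$, where $b_j$ lies in the stem $4\cdot3^{j+1}-2$, Hill, Hopkins, and Ravenel \cite{HHR11} proposed to detect these classes in $E_6^{hC_9}$ and to exclude $j\geq4$ by means of the following statements.

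\begin{conjecture}[{Hill--Hopkins--Ravenel; see \cite[Conjecture 0.1]{BR}}]\label{conj}
\leavevmode
\begin{enumerate}
\item (Periodicity) The homotopy groups of $E_6^{hC_9}$ repeat with period $972$.
\item (Gap) They vanish in degree $-2$.
\end{enumerate}
\end{conjecture}

Belmont and Ray \cite[Theorem 0.6]{BR} computed the $E_2$ page of the homotopy fixed points spectral sequence (hfpss) for $E_6^{hC_9}$ in positive filtration, as a module over a subring. Their theorem assumes the case $p=3$, $k=2$ of a conjecture of Hill--Hopkins--Ravenel and Ray on the action of $C_{p^k}$ at height $p^{k-1}(p-1)$ \cite[Conjecture 0.3]{BR}.

A recent preprint of OpenAI \cite{Ope} proves that case, and solves the $3$-primary Kervaire problem by a route that avoids Conjecture \ref{conj}. It also shows that part (2) is false as stated, since transfers give elements of infinite order in every even degree. It leaves open both part (1) and the natural repair of part (2), that $\pi_{-2}E_6^{hC_9}$ is torsion-free.

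We first extend the theorem of Belmont and Ray, without hypotheses and with its ring structure, to all odd primes, all heights, and all cyclic $p$-subgroups. We then settle the two open questions.

\medskip\noindent\textbf{Notation.}
The prime $p$ is odd, $\kk$ is a perfect field containing $\F_{p^h}$, and $\W=\W(\kk)$. Let $\Gamma$ be the Honda formal group of height $h$ over $\kk$, with automorphism group $\mathbb S_h$ and Lubin--Tate spectrum $E=E_h$. We write $E_*$ for $\pi_*E$ and $\m$ for its maximal graded ideal. Completions of graded rings are taken degreewise.

When $\mathbb S_h$ has a subgroup $C=\langle\sigma\rangle$ of order $p$, we write $h=(p-1)n$. The trace and norm for $C$ are $\Tr$ and $N$, and $\OO=\Z_p[C]/(\Tr)\cong\Z_p[\zeta_p]$. The periodicity class in $\HH^2$ of a cyclic group is $b$. We put $q_i=2(p^i-1)$, and $\doteq$ means equality up to a unit of $\Z_{(p)}$.
\medskip

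Let $M$ be the covariant Dieudonn\'e module of $\Gamma$, placed in degree $-2$. Let $I$ be the kernel of $\Sym_\W M\to\Sym_\kk\Lie\Gamma$, and choose $x\in M$ outside $I$.

\begin{theorem}\label{thm:action}
Let $G\subset\mathbb S_h$ be finite and let $\Delta=\prod_{g\in G}gx$. There is a $G$-equivariant isomorphism of graded $\W$-algebras $E_*\cong(\Delta^{-1}\Sym M)^\wedge_I$.
\end{theorem}

For $G=C_{p^k}$, the module $M$ is free of rank $m=n/p^{k-1}$ over the discrete valuation ring $\W[G]/(\Tr)$. The case $m=1$ is \cite[Conjecture 0.3]{BR} for odd $p$. A choice of basis presents $M$ by generators $x_a$, indexed by a free $G$-set $X$ with $m$ orbits, and relations $\sum_{a\in j}x_a=0$ for $j\in X/C$. We take $x$ to be one of the $x_a$, and set
\[
d_j=\prod_{a\in j}x_a,\qquad T=\W[d_j:j\in X/C]\otimes\Lambda[c_j:j\in X/C].
\]
Let $\widehat T$ be the completion of $\Delta^{-1}T$ at $I\cap\W[d_j]$. The group $G/C$ acts on $\widehat T$ by permuting subscripts; let $\tr$ denote its trace.

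\begin{theorem}\label{thm:E2}
For $G=C_{p^k}\subset\mathbb S_h$ with $k\geq1$, there is an isomorphism of bigraded rings
\[
\HH^*(G;E_*)\cong\big(\widehat T^{G}/p\tr\widehat T\big)[b^{\pm1}],
\]
where $|d_j|=(0,-2p)$, $|c_j|=(1,-2)$, and $|b|=(2,0)$. In positive filtration this is the $E_2$ page of the hfpss for $E^{hG}$.
\end{theorem}

For the group of order $p$ we determine the whole Tate spectral sequence, and hence all the differentials in the hfpss. Put $u=b^{-1}$.

\begin{theorem}\label{thm:diff}
The Tate spectral sequence for $C$ acting on $E$ has
\[
E_2=\Pi\otimes\Lambda[y_1,\dots,y_n]\otimes\F_p[u^{\pm1}],\qquad
\Pi=\kk[[\,z_i\delta^{p^i-1}:1\leq i<n\,]][\delta^{\pm1}].
\]
The subring $\Pi\otimes\Lambda[y_1,\dots,y_n]$ consists of permanent cycles, and
\[
|\delta|=(2-2p,-2p),\qquad|y_i|=(q_i-2p^{i-1}+1,\,q_i),\qquad|z_i|=((p-1)q_i,\,pq_i).
\]
The differentials are generated multiplicatively by
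\[
d_{q_i+1}(u^{p^{i-1}})\doteq y_i,\qquad d_{(p-1)q_i+1}(u^{(p-1)p^{i-1}}y_i)\doteq z_i\qquad(1\leq i\leq n),
\]
where $z_n$ is a unit of $\Pi$.
\end{theorem}

\begin{theorem}[Periodicity]\label{thm:period}
If $G\subset\mathbb S_h$ is finite of order divisible by $p$, then $\pi_*E^{hG}$ has a unit of degree $2p^n|G|$. If $p^2\nmid|G|$, this is the least positive degree of a unit.
\end{theorem}

\begin{theorem}[Gap]\label{thm:gap}
At $p=3$, the map $\pi_{-2}E_6^{hC_9}\to\pi_{-2}E_6$ is injective.
\end{theorem}

Thus $E_6^{hC_9}$ is $486$-periodic and its $\pi_{-2}$ is torsion-free. The central element $-1$ acts on $\pi_{-2}E_6$ by $-1$, so both parts of Conjecture \ref{conj} hold verbatim for $C_{18}=C_9\times\{\pm1\}$.

\begin{remark}
It is shown in \cite[\S2]{Ope} that a class detected by $b_j$, $j\geq2$, has nonzero image in $\pi_*E_6^{hC_9}$. With this input, Theorems \ref{thm:period} and \ref{thm:gap} exclude $j\geq4$ in the way Hill, Hopkins, and Ravenel intended. Conversely, the survival of $b_3$ proved in \cite{Ope} rules out the period $162$, and so implies that $486$ is minimal. No proof below depends on \cite{Ope}. For $k\geq2$ we do not determine all the differentials for $C_{p^k}$, nor the minimal period in general.
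\end{remark}

Theorem \ref{thm:action} is a form of a conjecture of Hopkins. At height $p-1$, the action and the hfpss go back to Hopkins and Miller (see \cite{Nave}), and Ray \cite{Ray25} treats the action using curves. That paper cites a manuscript \cite{Ray26} on height $p^{k-1}(p-1)$ which we have not seen, and we claim no priority for the case $m=1$ of Theorem \ref{thm:action}. The pattern in Theorem \ref{thm:diff} is due to Hill, Hopkins, and Ravenel, whose work on $C_p$ is sketched in \cite{Hill}, assuming Hopkins' conjecture, and announced in \cite{Ra23}. We know of no published proof. The differentials needed at $p=n=3$ for the Kervaire problem are obtained in \cite{Ope} by another method. At the prime $2$, see \cite{BHSZ} for the action of cyclic groups and \cite{DHL} for periodicity. Related orientation bounds at odd primes appear in \cite{BC}.

\medskip\noindent\textbf{Outline.}
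Section \ref{sec:model} computes the Tate cohomology of the completed symmetric algebra. Section \ref{sec:action} identifies that algebra with $E_*$, by deforming to a $p$-divisible group with a large \'etale part. Section \ref{sec:period} proves periodicity using a transgression theorem. Section \ref{sec:diff} identifies the transgressed classes by an Adem relation. Section \ref{sec:gap} proves the gap theorem.

\section{Tate cohomology of the linear model}\label{sec:model}

In this section $G=C_{p^k}$ and $A=\Sym M$. We use a Koszul resolution in place of the Serre spectral sequence of \cite{BR}. Its simplest case is the following standard fact.

\begin{lemma}\label{lem:sym}
Let $Y$ be a $\Z_p[C]$-module. Then $\HH^s(C;Y\otimes\Sym^j\OO)$ is $\HH^s(C;Y)$ if $j\equiv0\pmod p$, is $\HH^{s+1}(C;Y)$ if $j\equiv1\pmod p$, and is zero otherwise.
\end{lemma}
\begin{proof}
Use the $\Z_p$-split sequence $0\to\Sym^{j-1}\Z_p[C]\to\Sym^j\Z_p[C]\to\Sym^j\OO\to0$. The monomial basis shows that the middle term is free if $p\nmid j$, and is the sum of $\Z_p$ and a free module if $p\mid j$.
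\end{proof}

\begin{proposition}\label{prop:poly}
There is a ring isomorphism $\HH^*(G;A)\cong(T^G/p\tr T)[b^{\pm1}]$.
\end{proposition}
\begin{proof}
The Koszul algebra $K=\W[x_a:a\in X]\otimes\Lambda[e_j:j\in X/C]$, with $\partial e_j=\sum_{a\in j}x_a$, is an equivariant resolution of $A$. Filtering by the number $i$ of exterior factors gives a multiplicative spectral sequence $\HH^s(G;K_i)\Rightarrow\HH^{s-i}(G;A)$.

Embed the ring $T$ in $K$ by $c_j\mapsto e_j$. The image is spanned by the monomials fixed by $C$. Every nontrivial subgroup of $G$ contains $C$, so the other monomials span a free $\W[G]$-module. Since $|G|$ is odd, $T$ is a permutation module. The initial page is therefore
\[
\HH^*(G;T)=(T^G/p\tr T)[b^{\pm1}].
\]

Give $e_j$, and each $x_a$ with $a\in j$, the $j$th unit vector of $\mathbb N^{X/C}$ as multidegree. The spectral sequence splits as a sum over $G$-orbits of multidegrees. The part of $T$ in multidegree $\nu$ is zero unless every entry of $\nu$ is $0$ or $1$ modulo $p$. In that case it lies in $K_{i(\nu)}$, where $i(\nu)$ counts the entries congruent to $1$. Each summand thus occupies a single filtration, so there are no differentials or additive extensions.

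If $T$ is nonzero in multidegrees $\nu$, $\nu'$, and $\nu+\nu'$, then $i(\nu+\nu')=i(\nu)+i(\nu')$, because $p>2$. Hence there are no hidden products. Replacing $e_j$ by $c_j=be_j$ gives the stated grading.
\end{proof}

\begin{proposition}\label{prop:complete}
There is a ring isomorphism $\HH^*(G;(\Delta^{-1}A)^\wedge_I)\cong(\widehat T^G/p\tr\widehat T)[b^{\pm1}]$.
\end{proposition}
\begin{proof}
The ring $A$ is finite over the Noetherian ring $A^G$, and the invariant prime $I$ is the only prime above $I\cap A^G$. So $(\Delta^{-1}A)^\wedge_I$ is obtained from $A$ by flat base change over $A^G$. Its Tate cohomology is the completion of $\Delta^{-1}\HH^*(G;A)$ at $I\cap A^G$.

Let $D=\W[d_j]^G$. By Proposition \ref{prop:poly}, the class in $\HH^0(G;A)$ of any $f\in I\cap A^G$ is the sum of some $f_0\in D$ and a nilpotent element. The map $A^G\to A/I=\kk[x]$ factors through $\HH^0(G;A)$ and has reduced target, so $f_0\in I$. We may therefore complete at $I\cap D$ instead. The same flatness argument, applied to $T$ over $D$, finishes the proof.
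\end{proof}

\begin{remark}
For $p=3$, $k=2$, $m=1$, the fixed monomials $\Delta^i$ and $c_1c_2c_3\Delta^i$ have order $9$, and all other orbit sums have order $3$, in agreement with \cite[Theorem 0.6]{BR}. The relation $\tr(c_1)\tr(c_1c_2)=3c_1c_2c_3$, which is hidden in the Serre spectral sequence, already holds in $T$.
\end{remark}

\section{Linearizing the action}\label{sec:action}

In this section we prove Theorems \ref{thm:action} and \ref{thm:E2}. Let $L=\pi_{-2}E$, the Lie algebra of the universal deformation. We say that $L^j=\pi_{-2j}E$ has \emph{weight} $j$. Let $\Omega_j=\Omega_1\otimes L^{j-1}$ be the weight $j$ part of the module of continuous differentials of $E_*$ over $\W$. We use three facts from deformation theory.

\begin{enumerate}
\item[(D1)] Let $\mathbb D$ be the covariant Dieudonn\'e crystal of the universal $p$-divisible group, evaluated on $\pi_0E$. Its connection extends the Hodge map $\mathbb D\to L$ to a map into the module $\Omega_1$ of $1$-jets of $L$. This is an $\mathbb S_h$-equivariant isomorphism $\mathbb D\cong\Omega_1$, because the Kodaira--Spencer map is an isomorphism \cite{Me,GH}. At the closed point it gives $M/p\cong L/(p,\m^2)L$.

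\item[(D2)] The deformations of $\Gamma_{\bar\kk}$ as a strict formal $\OO$-module are classified by the ring $\W(\bar\kk)[\zeta_p][[w_1,\dots,w_{n-1}]]$. For $n>1$ one may arrange that $[\zeta_p-1](\xi)\equiv w_1\xi^p$ modulo $(\zeta_p-1,\xi^{p+1})$ \cite[\S4]{Dr}.

\item[(D3)] Over an Artinian local ring $R$ with algebraically closed residue field, the extensions of $P\otimes\mathbb Q_p/\Z_p$ by a connected $p$-divisible group $\mathbf G$ are naturally classified by $\Hom(P,\mathbf G(R))$, for $P$ a finite free $\Z_p$-module \cite[Appendix]{Me}.
\end{enumerate}

Fix a $p$-typical complex orientation $\xi$ of $E$. For $\gamma\in\mathbb S_h$ of order $p^k$, write
\begin{equation}\label{eq:coord}
\gamma\xi=\xi+\sum_{j\geq p-1}a_j(\gamma)\xi^{j+1},\qquad a_j(\gamma)\in\pi_{2j}E.
\end{equation}
The isogeny $\gamma-1$ of $\Gamma$ has height $m=n/p^{k-1}$, so $a_{p^m-1}(\gamma)$ is a unit. Iterating \eqref{eq:coord} for $\sigma$ shows that $\Tr a_{p-1}(\sigma)=0$.

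Everything reduces to the following statement about the group of order $p$.

\begin{proposition}\label{prop:trace}
Every element of $L/(p,\m^2)L$ lifts to an element of $L$ of trace zero.
\end{proposition}

Fix a generator $x'$ of $L$. If $n=1$, then $a_{p-1}(\sigma)N(x')$ is a generator of $L$ of trace zero, and its translates span the cyclic module $M/p$. This proves the proposition for $n=1$. It also identifies $E_*$ with the model in that case, so that
\begin{equation}\label{eq:n=1}
\HH^*(C;E_*)=\kk[d^{\pm1},b^{\pm1}]\otimes\Lambda[c]\qquad(n=1),
\end{equation}
where $d$ has weight $p$, and $c$ is odd of weight $1$.

\begin{lemma}\label{lem:generic}
Let $\mathbf H$ be a one-dimensional $p$-divisible group of height $h$ with an action of $\OO$, over an algebraically closed field $K$ of characteristic $p$. Suppose its connected part has height $p-1$. Let $(S,\n_S)$ be the universal equicharacteristic deformation ring of $\mathbf H$ together with a basis of its Lie algebra. Then $S$ is $C$-equivariantly the completed symmetric algebra on $\n_S/\n_S^2$.
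\end{lemma}
\begin{proof}
We have $\mathbf H=\mathbf H^0\times(\OO\otimes\mathbb Q_p/\Z_p)^{n-1}$. Let $\mathbf G$ be the universal deformation of $\mathbf H^0$, over a ring $R$, and let $L_0=\Lie\mathbf G$. By (D3), the deformation space of $\mathbf H$ is the $(n-1)$-fold fiber power over $R$ of $\Hom(\OO,\mathbf G)$. Let $\mathcal I$ be the ideal of the zero section in one factor. Then
\[
L_0\otimes_R\mathcal I^j/\mathcal I^{j+1}\cong L_0^{1-j}\otimes\Sym^j\OO .
\]
By Lemma \ref{lem:sym} and \eqref{eq:n=1}, $\HH^0$ of this module vanishes for every $j$. Successive approximation gives $\HH^0(C;L_0\otimes\mathcal I^2)=0$.

The element $1\otimes1\in R\otimes\OO=L_0\otimes\mathcal I/\mathcal I^2$ has trace zero, so it lifts to an element of $L_0\otimes\mathcal I$ of trace zero. Using the basis of the Lie algebra, we obtain one element of $\n_S$ of trace zero from each of the $n-1$ factors. A trace-zero generator of $L_0$, minus its constant term, gives one more. The translates of these $n$ elements span a subrepresentation of dimension at most $h$. It surjects onto the $h$-dimensional space $\n_S/\n_S^2$, and so maps isomorphically.
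\end{proof}

Let $\bar E_*=E_*/p$, with the maximal ideal $\n=(\m,x'-1)$, and put $V=\n/\n^2\cong M/p$.

\begin{lemma}\label{lem:special}
If $n>1$, every element of $V$ lifts to an element of $\n$ of trace zero.
\end{lemma}
\begin{proof}
Put $R=\bar\kk[[s]]$. In (D2), set $\zeta_p=1$, $w_1=s$, and the other $w_i$ equal to zero. On this deformation $\sigma$ lifts to an automorphism acting trivially on the Lie algebra. We obtain a $C$-invariant map
\begin{equation}\label{eq:curve}
\iota\colon\bar E_*\to R,\qquad\iota(x')=1.
\end{equation}
Over an algebraic closure $K$ of $\bar\kk((s))$, the associated $p$-divisible group satisfies the hypothesis of Lemma \ref{lem:generic}.

Let $\mathcal J$ be the kernel of $R\otimes_\kk\bar E_*\to R$. The ring $\bar E_*$ has a $p$-basis with $h$ elements, so $(R\otimes\bar E_*)/\mathcal J^j$ is a truncated polynomial algebra on $h$ variables over $R$. Setting $s=0$ gives $\bar\kk\otimes\bar E_*/\n^j$. Tensoring with $K$ gives $S/\n_S^j$, since the Kodaira--Spencer map remains an isomorphism at this point.

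By (D1), $\mathcal J/\mathcal J^2\cong R\otimes\mathbb D$ is an $R\otimes\OO$-module. It is free, by Nakayama's lemma and a rank count. Hence $\mathcal J^j/\mathcal J^{j+1}\cong R\otimes\Sym^j(\OO^n)$ has $R$-free Tate cohomology. The connecting map
\[
\HH^{-1}(C;\mathcal J/\mathcal J^j)\to\HH^0(C;\mathcal J^j/\mathcal J^{j+1})
\]
vanishes after tensoring with $K$, by Lemma \ref{lem:generic}. Its target is torsion-free, so it vanishes. Thus elements of trace zero lift through every stage. Setting $s=0$ and applying a $\kk$-linear retraction $\bar\kk\to\kk$ proves the lemma for the $\n$-adic completion of $\bar E_*$.

Finally, $\bar E_*$ is finite over the Noetherian ring $\bar E_*^C$, and $\n$ is the only prime above its contraction. By flatness of completion, the kernel of $\Tr$ on $\bar E_*$ is dense in its kernel on the completion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
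We may assume $n>1$. For $y\in E_*$, let $[y]\in V/(\sigma-1)V$ be the class of $dy$ at $\n$. Since $V$ is free over $\kk[\sigma]/(\sigma-1)^{p-1}$ and $p>2$, we have $V^C\subset(\sigma-1)V$. So $[y]=0$ for invariant $y$. If $\Tr y=pw$, then $w$ is invariant, $\Tr(y-w)=0$, and $[y-w]=[y]$. By Lemma \ref{lem:special}, the classes $[y]$ of homogeneous elements of trace zero therefore span $V/(\sigma-1)V$.

Let $y$ be such an element, of weight $j\not\equiv1\pmod p$. We claim that $[y]=0$. By (D2) there is a $C$-invariant point $\pi_0E\to\W'=\W(\bar\kk)[\zeta_p]$ at which $\sigma$ acts on $L$ by a primitive $p$th root of unity $\zeta$. The fiber of $\mathbb D$ there is free over the local ring $\W'\otimes\OO$. On the fiber of $\Omega_j=\mathbb D\otimes L^{j-1}$, the trace acts by the element $\sum_{i=0}^{p-1}\zeta^{i(j-1)}\otimes\sigma^i$ of this ring. That element is nonzero, since it maps to $p$ under $\sigma\mapsto\zeta^{1-j}$. It kills $dy$, so the coordinates of $dy$ lie in the maximal ideal. This proves the claim.

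If $j\equiv1\pmod p$, multiplying by a power of $N(x')$ moves $y$ into $L$ without changing $[y]$. So the trace-zero elements of $L$ surject onto $V/(\sigma-1)V$, and hence onto $V$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:action} and \ref{thm:E2}]
A Sylow $p$-subgroup $P$ of $G$ is cyclic, being an odd $p$-group of units in a division algebra. If $P\neq1$, then $M$ is free over $\W[P]/(\Tr)$, and the trace-zero elements of $L$ form a module over the same ring. By Proposition \ref{prop:trace}, the map $M\to L/(p,\m^2)L$ of (D1) has a $P$-equivariant lift $M\to L$. If $P=1$, take any $\W$-linear lift. Averaging over $G/P$ makes the lift $G$-equivariant.

Extend $x$ to a basis $x,m_1,\dots,m_{h-1}$ of $M$ with $m_i\in I$. Then $(\Delta^{-1}\Sym M)^\wedge_I=\W[[m_i/x]][x^{\pm1}]$. The element $x$ maps to a generator of $L$, and $p$ and the $m_i/x$ map to a regular system of parameters of $\pi_0E$. This proves Theorem \ref{thm:action}, and Theorem \ref{thm:E2} follows from Proposition \ref{prop:complete}.
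\end{proof}

\section{Periodicity theorem}\label{sec:period}

In this section we construct orientations of multiples of one-dimensional representations, and combine them using norms. Filtered spectra are $p$-local, and their filtrations are decreasing. The \emph{leading term} $\bar y$ of $y\in\pi_*F^t$ is its image in $\pi_*\gr^tF$. Homology has coefficients in $\F_p$, and we denote a homotopy class and its Hurewicz image by the same letter. A filtered $E_\infty$-ring has Dyer--Lashof operations $Q^s\colon H_*F^t\to H_*F^{pt}$.

We begin with a version of Kudo's transgression theorem; compare \cite[Chapters V and VI]{BMMS}. Let $F$ be a filtered $E_\infty$-ring with an extension $\nu\colon S^0/p\to F^0$ of its unit. The bottom two cells of the extended power $D_pS^{2e-1}$ form a Moore spectrum. So a class $y\in\pi_{2e-1}F^r$ determines a map $f\colon S^{2pe-2}/p\to F^{pr}$. Let $\mathsf By\in\pi_{2pe-2}F^{pr}$ be its restriction to the bottom cell. Let $\mathsf Py\in\pi_{2pe-1}F^{pr}$ be the composite
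\[
S^{2pe-1}\to S^0/p\wedge F^{pr}\xrightarrow{\ \nu\ }F^0\wedge F^{pr}\to F^{pr},
\]
whose first map is dual to $f$. In homology, for some $\tau\in H_1F^0$,
\begin{equation}\label{eq:hurewicz}
\mathsf By\doteq\beta Q^ey,\qquad\mathsf Py\doteq Q^ey+\tau\cdot\mathsf By.
\end{equation}

\begin{lemma}\label{lem:kudo}
Let $r\geq1$, and suppose $w\in\pi_{2e}\gr^0F$ lifts to $F^0/F^r$ with boundary $y$. Then, up to units:
\begin{enumerate}
\item $w^p$ lifts to $F^0/F^{pr}$ with boundary $\mathsf Py$;
\item $w^{p-1}\bar y$ lifts to $F^r/F^{pr}$ with boundary $\mathsf By$.
\end{enumerate}
\end{lemma}
\begin{proof}
The lift is a map $Y\to F$, where $Y^t=S^{2e-1}$ for $0<t\leq r$ and $Y^t=0$ otherwise. It induces a map $D=D_pY\to F$. The nonzero layers of $D$ are among the spectra $\gr^{jr}D=D_{p-j}S^{2e}\wedge D_jS^{2e-1}$. This is $S^{2pe-1}$ for $j=1$, representing $w^{p-1}\bar y$, and is zero for $1<j<p$. Since $D^0=0$, the sequence $D^{pr}\to D^1\to\gr^rD$ is a cofiber sequence
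\[
D_pS^{2e-1}\to\Sigma^{-1}D_pS^{2e}\to S^{2pe-1}.
\]
The middle term is $(2pe-1)$-connective. So the boundary of the right-hand sphere generates $\pi_{2pe-2}D_pS^{2e-1}$, which proves (2).

The first map is injective on $H_{2pe-1}$. Its restriction to the Moore spectrum is therefore, up to a unit, the pinch map followed by the inclusion of the bottom cell. That cell maps to the boundary $\partial(w^p)\in\pi_{2pe-1}F^1$. Hence the image of $f$ in $F^1$ is the pinch map followed by $\partial(w^p)$, up to a unit. Since $\nu$ extends the unit, $\mathsf Py$ maps to a unit multiple of $\partial(w^p)$. This proves (1).
\end{proof}

For $K\subset G$, tensor induction and multiplication turn a Borel $K$-map $S^V\to\tau_{\geq t}E$ into a Borel $G$-map $S^{\Ind V}\to\tau_{\geq[G:K]t}E$. We write $N_K^G$ for this norm. From now on $x\in L$ is a generator of trace zero. For a cyclic group $G\supset C$ we have
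\begin{equation}\label{eq:norm1}
\sum_{j=0}^{p-1}\frac{\sigma^jx}{x}=0,\qquad N_1^G\Big(\frac{\sigma^jx}{x}\Big)=1\in\pi_0E^{hG}.
\end{equation}
Indeed, $\sigma$ acts on the complex regular representation through the connected group of equivariant unitary maps, so the units $N_1^G(\sigma^jx)$ and $N_1^G(x)$ are equal.

The next lemma uses a coefficient of \eqref{eq:coord} to produce nilpotence. This idea is taken from \cite[\S2]{Ope}.

\begin{lemma}\label{lem:nil}
Let $G=\langle\gamma\rangle\subset\mathbb S_h$ have order $p^k$, let $G'$ be its subgroup of index $p$, and put $m=n/p^{k-1}$ and $U^t=(\tau_{\geq t}E^{hG'})^{t(G/G')}$. Then $p=0$ in $\pi_0U^0$. The norm of the unit $a=a_{p^m-1}(\gamma)$ is zero in $\pi_{q_m}U^0$, and the maps $U^{t+|G|q_m}\to U^t$ are null.
\end{lemma}
\begin{proof}
Let $\mathbf E$ be the cofree genuine $G$-spectrum on $E$. Consider the lax monoidal functor
\[
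\Theta Y=(Y^{G'})^{t(G/G')}=\Phi^GF(E(G/G')_+,Y).
\]
It receives a map from $\Phi^G$, and satisfies $\Theta(S^V\wedge Y)\simeq S^{V^G}\wedge\Theta Y$ and $\Theta\tau_{\geq t}\mathbf E=U^t$. The Hill--Hopkins--Ravenel norm \cite{HHR16} of $\tau_{\geq0}E$ is connective, so its multiplication map to $\mathbf E$ lifts to $\tau_{\geq0}\mathbf E$. We obtain a ring map
\[
\varphi\colon\tau_{\geq0}E\simeq\Phi^GN_1^G\tau_{\geq0}E\to U^0,
\]
which sends a homotopy class to the image of its norm. Applying $\varphi$ to \eqref{eq:norm1} gives $p=0$.

Precomposing the multiplication map with $N_1^G(\gamma)$ is the same as postcomposing it with $\gamma$. Since $\gamma$ acts as the identity on geometric fixed points, $\varphi\gamma\simeq\varphi$. Now $\varphi(\xi)$ is a complex orientation of $U^0$, so \eqref{eq:coord} gives $\varphi(a_j(\gamma))=0$ for all $j$.

Let $\rho$ be the real regular representation of $G$. Multiplication by $N_1^G(a)$ is an equivalence $S^{q_m\rho}\wedge\mathbf E\to\mathbf E$, and $S^{-q_m\rho}\wedge\tau_{\geq t+|G|q_m}\mathbf E$ is $t$-connective. The canonical map therefore factors as
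\[
\tau_{\geq t+|G|q_m}\mathbf E\to S^{q_m\rho}\wedge\tau_{\geq t}\mathbf E\xrightarrow{N_1^G(a)}\tau_{\geq t}\mathbf E.
\]
The functor $\Theta$ takes the second map to multiplication by $\varphi(a)=0$.
\end{proof}

For the group $C$ we need to gain slightly more than the factor $p$ in Lemma \ref{lem:kudo}. The centralizer of $\sigma$ is the unit group of the maximal order in a division algebra of index $n$ over $\mathbb Q_p(\zeta_p)$. So it contains a group $\mu\cong\F_{p^n}^\times$ of roots of unity. Put
\[
E'=E^{h\mu},\qquad F^t=(\tau_{\geq t}E')^{tC}.
\]
Since $\mu$ contains the central subgroup $\F_p^\times$, the groups $\pi_*\gr^tF=\HH^{t-*}(C;\pi_tE')$ vanish unless $2p-2$ divides $t$.

\begin{lemma}\label{lem:nu}
There is an extension $\nu\colon S^0/p\to F^0$ of the unit whose composite to $\gr^0F$ is induced by an extension of the unit of $H\Z^{tC}$.
\end{lemma}
\begin{proof}
Let $A_0$ be the degree zero part of $N(x)^{-1}\Sym\OO$, a subring of $\pi_0E$. The norm of a sum is the sum of the norms plus the transfer of a polynomial in the conjugates of the summands. By \eqref{eq:norm1}, the class $p\in\pi_0E^{hC}$ is thus the transfer of some $w\in A_0$. Then $\Tr(w-1)=0$. Lemma \ref{lem:sym} gives $\HH^{-1}(C;A_0)=0$, so $w-1\in(\sigma-1)A_0$. Therefore $p$ is the transfer of $1$.

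This equation also holds in the subring $\pi_0(\tau_{\geq0}E')^{hC}$. It gives a map of arrows from $p\colon S^0\to S^0$ to $(\tau_{\geq0}E')_{hC}\to(\tau_{\geq0}E')^{hC}$. Let $\nu$ be the map of cofibers. After passing to $H\pi_0E'$, the homotopy filling the square is unique, since $\pi_1(H\pi_0E')^{hC}=0$. So it agrees with the one coming from $H\Z$.
\end{proof}

\begin{proposition}\label{prop:y}
For each $i\geq1$, the class $u^{p^{i-1}}$ lifts to $F^0/F^{q_i}$ with a boundary $y_i\in\pi_{2p^{i-1}-1}F^{q_i}$, in such a way that $y_{i+1}\doteq\mathsf Py_i$ in $F^{pq_i}$. Let $g_i\in\pi_{q_i}E'$ be an element of trace zero representing $\bar y_i$. Then $z_i=\mathsf By_i$ has leading term $\bar z_i\doteq N(g_i)b^{(p-1)q_i/2}$.
\end{proposition}
\begin{proof}
The class $y_1$ exists since $F^1=F^{q_1}$. Suppose we have $y_i$. The leading terms of $\mathsf Py_i$ and $\mathsf By_i$ are computed from $\bar y_i$ in $\gr F$. This graded $E_\infty$-ring depends functorially on the graded ring $\pi_*E'$ with its $C$-action. By Lemma \ref{lem:nu}, both operations are natural for equivariant maps of graded rings. We may therefore compute in the universal example $\Sym\OO$, whose generator $g$ has degree $q_i$ and maps to $g_i$.

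Lemma \ref{lem:sym} gives $\HH^{\mathrm{odd}}(C;\Sym^p\OO)=0$. So $\mathsf Py_i$ lifts to $F^{pq_i+1}=F^{pq_i+2p-2}=F^{q_{i+1}}$. By Lemma \ref{lem:kudo}, a unit multiple of this lift serves as $y_{i+1}$.

The group $\HH^{\mathrm{even}}(C;\Sym^p\OO)$ is spanned by $N(g)$. To see that its coefficient in $\bar z_i$ is nonzero, map to $\F_p[g]$ with trivial action. The class $\bar y_i$ becomes $g\alpha b^l$, where $\alpha$ generates $H^1(C;\F_p)$. By the Cartan formula and $\beta P^0\alpha\doteq b$, the operation $\mathsf B$ takes this to a unit multiple of $g^pb^{pl+1}$.
\end{proof}

For finite $K\subset\mathbb S_h$, let $\mathcal L_K$ be the group of virtual complex representations $V$ admitting a Borel $K$-map $S^V\to E$ whose underlying class is a unit. Norms show that $\Ind_K^G\mathcal L_K\subset\mathcal L_G$.

\begin{proposition}\label{prop:orient}
If $G\subset\mathbb S_h$ is cyclic of order $p^k$ and $\lambda$ is a character of $G$ of order $p$, then $p^{n+k-1}(\lambda-1)\in\mathcal L_G$.
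\end{proposition}
\begin{proof}
Use the notation of Lemma \ref{lem:nil}, and put $B=E^{hG'}$ and $V=p^e(\lambda-1)$. It suffices to lift the orientation class in $\pi_0(S^V\wedge H\pi_0B)^{h(G/G')}$ to $\tau_{\geq0}B$ for some $e\leq n+k-1$. The obstruction lies in
\[
\pi_{-1}(S^V\wedge\tau_{\geq1}B)^{h(G/G')}\cong\pi_{2p^e-1}U^1,
\]
where the isomorphism holds because the homotopy orbits are $1$-connective. Up to a unit it is the boundary of $b^{-p^e}\in\pi_*\gr^0U$. By Lemma \ref{lem:nil}, it vanishes if it lifts to $U^r$ for some $r>p^kq_m$.

If $k=1$, take $e=n$. Proposition \ref{prop:y} gives $r=q_{n+1}>pq_n$. If $k\geq2$, take $e=m+k+1$, which is at most $n+k-1$ because $n-m\geq2$. Applying Lemma \ref{lem:kudo}(1) to $U$ repeatedly, starting from $r=1$, gives $r=p^e>p^kq_m$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{thm:period}]
First let $G=C_{p^k}$. Let $G_j$ be its subgroup of order $p^j$, and put $\rho_j=\mathbb C[G/G_j]$. Since $E$ is $2$-periodic, $\rho_0\in\mathcal L_G$. Sum Proposition \ref{prop:orient} over the characters of $G_j$ of order $p$, and induce up to $G$. This gives
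\[
p^{n+j-1}(\rho_{j-1}-p\rho_j)\in\mathcal L_G\qquad(1\leq j\leq k).
\]
The sum over $j$ telescopes to $p^n\rho_0-p^{n+k}$. Hence $p^{n+k}\in\mathcal L_G$, and there is a unit $w$ of degree $2p^{n+k}$.

In general, the kernel of the action of $G$ on $\Lie\Gamma$ is its Sylow $p$-subgroup $P$. Let $w$ be the unit just found for $P$, and let $l=[G:P]$. The transfer of $w^l$ to $\pi_*E^{hG}$ reduces to $lw^l$ modulo $\m$, so it is a unit of degree $2p^n|G|$.
\end{proof}

\section{Differentials for the subgroup of order $p$}\label{sec:diff}

Lemma \ref{lem:kudo} and Proposition \ref{prop:y} supply the formulas in Theorem \ref{thm:diff}. In this section we show that $\bar y_i$ and $\bar z_i$ are generators of the $E_2$ page.

Apply Theorem \ref{thm:action} to $C\times\mu$, and let $\chi$ be the character of $\mu$ on $\Lie\Gamma$. The module $M$ is the sum of the eigenspaces for $\chi^{p^j}$, $1\leq j\leq n$. Frobenius permutes these up to isogeny, so each is free of rank one over $\W\otimes\OO$. Choose generators $x_j$, with $x_n=x$. If $J$ is the ideal of $E_*$ generated by $(\sigma-1)E_*$, then
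\[
E_*/J=\kk[[x_1/x,\dots,x_{n-1}/x]][x^{\pm1}].
\]
For homogeneous $g$, write its image here as a power of $x$ times a power series. Let $\ell_n(g)$ be the constant term of that series, and for $j<n$ let $\ell_j(g)$ be the coefficient of $x_j/x$. The numbers $p^j-1$ for $1\leq j\leq n$ are distinct modulo $p^n-1$. Comparing characters of $\mu$ therefore gives
\begin{equation}\label{eq:ell}
\ell_j(g)=0\quad\text{for }g\in\pi_{q_i}E',\ 1\leq i\leq n,\ j\neq i.
\end{equation}

The norm induces a ring map $E_*/J\to\HH^0(C;E_*)$ taking $x_j$ to $d_j$. The elements $t_j=x_jd_n^{-p^{j-1}}$ have trace zero and lie in $\pi_{q_j}E'$. Taking $\mu$-invariants in Theorem \ref{thm:E2}, we get
\begin{equation}\label{eq:E2'}
\pi_*\gr F=\kk[Nt_1,\dots,Nt_{n-1},(Nt_n)^{\pm1},b^{\pm1}]^\wedge\otimes\Lambda\big[[t_1],\dots,[t_n]\big],
\end{equation}
where the completion is at $(Nt_1,\dots,Nt_{n-1})$, and $[t_j]\in\HH^1$ is the class of $t_j$.

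The next lemma is a standard type of power operation calculation; compare \cite{Hahn}.

\begin{lemma}\label{lem:theta}
Let $i<n$ and $g\in\pi_{q_i}E'$, with $\ell_i(g)\neq0$. There are $g'\in\pi_{q_{i+1}}E'$ and $\omega\in H_{2p-2}\tau_{\geq0}E'$ such that $\ell_{i+1}(g')\neq0$ and
\[
Q^{p^i}g=g'+\omega g^p\quad\text{in }H_*\tau_{\geq pq_i}E'.
\]
\end{lemma}
\begin{proof}
Let $w\in E^2(BC_p)$ be the Euler class. Modulo $(p,w^p)$, the total power operation on $E_*$ has the form $P(f)=f^p+\theta(f)w^{p-1}$.

The bottom three cells of $D_pS^{q_i}$ have dimensions $pq_i$, $q_{i+1}-1$, and $q_{i+1}$. Since $\alpha_1=0$ in $\pi_*E'$, their smash product with $\tau_{\geq0}E'$ splits as a free module and a mod $p$ module. The extended power of $g$ is $g^p$ on the first summand. By evenness, on the second it factors through the top cell. The resulting class is a unit multiple of $\theta(g)$ modulo $(p,g)$. Passing to homology gives the displayed formula, with $g'\doteq\theta(g)$ modulo $(p,g)$.

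It remains to compute $\theta(g)$. Write $[p](\xi)=\sum r_j\xi^{j+1}$, $v_l=r_{p^l-1}$, and $I_l=(p,\dots,v_{l-1})$. The ideals $I_l$ define an $\mathbb S_h$-stable full flag in $M/p$, and $v_lx^{p^l}$ has character $\chi^{p^l}$ modulo $I_l$. A uniformizer of $\operatorname{End}\Gamma$ acts on $M/p$ with a single Jordan block, so there is only one stable subspace of each dimension. The subspace $(\sigma-1)M/p$ is stable of codimension $n$. Comparing characters, we find that for $l=h-n+i$,
\[
(J,x_1,\dots,x_i)+\m^2=I_{l+1}+\m^2.
\]
Thus $g$ is a unit multiple of $v_l$ modulo $I_l+\m^2$. Moreover $\ell_{i+1}$ kills $I_{l+1}+\m^2$ and does not kill $v_{l+1}$.

Now work modulo $(I_{l+1},w^p)$. The transfer $[p](w)/w$ vanishes, so $P$ is a ring homomorphism. The series $\phi(\xi)=P(\xi)$ is an Euler class for the tensor product of the tautological line bundle with $\mathbb C[C_p]$. It is therefore a unit multiple of $\xi^p-w^{p-1}\xi$. Naturality gives
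\[
\phi([p](\xi))=\sum_jP(r_j)\phi(\xi)^{j+1}.
\]
The left side begins with a unit multiple of $w^{p-1}v_{l+1}\xi^{p^{l+1}}$. On the right, a term with $j+1<p^{l+1}$ is a unit multiple of $\theta(r_j)w^{p-1}\xi^{p(j+1)}$, and the remaining terms are divisible by $\xi^{p^{l+2}}$. So $\theta(r_j)=0$ for $j+1<p^l$, and $\theta(v_l)$ is a unit multiple of $v_{l+1}$. As $\theta$ is additive and $\theta(ff')=f^p\theta(f')+f'^p\theta(f)$, it follows that $\theta(g)$ is a unit multiple of $v_{l+1}$ modulo $I_{l+1}+\m^2$.
\end{proof}

The Tate diagonal is lax symmetric monoidal \cite[\S III.3]{NS}. Composing it with the equivariant multiplication $(\tau_{\geq t}E')^{\wedge p}\to\tau_{\geq pt}E'$ gives a map of filtered $E_\infty$-rings
\[
\psi\colon\tau_{\geq t}E'\to F^{pt}.
\]
For $g\in\pi_tE'$, the leading term of $\psi(g)$ is a unit multiple of $N(g)b^{(p-1)t/2}$. The same construction applies to $E$.

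\begin{proposition}\label{prop:gens}
For $1\leq i\leq n$ we have $\ell_i(g_i)\neq0$.
\end{proposition}
\begin{proof}
In the Tate spectral sequence of the sphere, $u$ supports a differential hitting $P^1(b^{-1})\alpha_1\doteq b^{p-2}\alpha_1$. The image of $\alpha_1$ in $H^1(C;\pi_{2p-2}E)$ is represented by $a_{p-1}(\sigma)$, up to a unit. So $g_1\doteq a_{p-1}(\sigma)$ modulo $J$. This is a unit if $n=1$. If $n>1$, its image under \eqref{eq:curve} has valuation one, so it is not in $J+\m^2$. In both cases \eqref{eq:ell} gives $\ell_1(g_1)\neq0$.

Assume the statement for some $i<n$, and let $g'$ and $\omega$ be given by Lemma \ref{lem:theta} for $g=g_i$.

\emph{Step 1: a relation in homology.} By Proposition \ref{prop:y}, we have $\psi(g_i)=\lambda z_i+\epsilon$, with $\lambda\in\F_p^\times$ and $\epsilon\in\pi_{q_i}F^{q_{i+1}}$. Put $e=p^{i-1}$. Apply $\beta Q^{pe}$ to the relation $y_{i+1}\doteq Q^ey_i+\tau z_i$ from \eqref{eq:hurewicz}. The Cartan formula gives $\beta Q^{pe}(\tau z_i)=(\beta Q^1\tau)z_i^p$. The Adem relation $Q^{pe}\beta Q^e=\beta Q^{pe}Q^e$ \cite[III.1.1]{BMMS} then gives
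\[
z_{i+1}\doteq Q^{pe}z_i\pmod{z_i}\qquad\text{in }H_*F^{p^2q_i}.
\]
Since $\psi$ commutes with $Q^{pe}$, there is a $\lambda'\in\F_p^\times$ for which the class
\[
Z=\psi(g')-\lambda'z_{i+1}-Q^{pe}\epsilon+\psi(\omega)\epsilon^p\in H_*F^{pq_{i+1}}
\]
maps to a multiple of $z_i$ in $H_*F^{p^2q_i}$.

\emph{Step 2: a sparse quotient.} Let $\bar F$ be the filtered $F$-module obtained by successively coning off $z_i$, the classes $\psi(t_j)$ for $j\neq i,i+1,n$, and, if $i+1<n$, the class $\psi(t_{i+1})^2$. By the inductive hypothesis, their leading terms form a regular sequence in \eqref{eq:E2'}. So $\gr^t\bar F$ can be nonzero only if
\[
t/2\equiv\Sigma\quad\text{or}\quad t/2\equiv\Sigma+p(p^{i+1}-1)\pmod{p(p^n-1)},
\]
where $\Sigma$ is a sum of distinct numbers $p^j-1$ with $1\leq j\leq n$.

Let $2\leq r\leq n$. If all the indices in $\Sigma$ are at most $r$, then $\Sigma<p^{r+1}/2\leq p^{r+1}-p^2$. Otherwise $\Sigma\geq p^{r+1}-1$. Thus $0\leq\Sigma<p(p^n-1)$, and $\Sigma$ avoids the interval $[p^{r+1}-p^2,\,p^{r+1}-p)$. Taking $r=i+1$ for the first congruence and $r=n$ for the second, we see that $\gr^t\bar F=0$ for $p^2q_i\leq t<pq_{i+1}$. Hence $\bar F^{pq_{i+1}}\simeq\bar F^{p^2q_i}$, and $Z$ maps to zero in $H_*\bar F^{pq_{i+1}}$.

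\emph{Step 3: leading terms.} Put $\mathfrak a=J+(x_j:j\neq i+1,n)+(x_{i+1}^{p+1})$ if $i+1<n$, and $\mathfrak a=\m$ if $i+1=n$. The group $C$ acts trivially on $E_*/\mathfrak a$. Let $R$ be the graded $E_\infty$-ring with $R^t=(\Sigma^tH(E_*/\mathfrak a)_t)^{tC}$. The map $\gr F\to R$ sends norms to $p$th powers. So it kills the classes coned off in Step 2, and factors as a module map through $\gr\bar F$.

It also kills $\bar\epsilon$. Indeed, $\bar\epsilon$ is an even class of weight prime to $p$, so by \eqref{eq:E2'} it lies in the ideal generated by products of two odd classes. Such products vanish in $\pi_*R$. Since the Hurewicz map of the $H\F_p$-module $R$ is injective, the vanishing of $Z$ now says that $(g')^p\doteq g_{i+1}^p$ modulo $\mathfrak a$. The left side is nonzero. By \eqref{eq:ell}, this forces $\ell_{i+1}(g_{i+1})\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
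We now write $y_i$ and $z_i$ for the images of their leading terms in $\HH^*(C;E_*)$. Let $\Pi$ be the ring of leading terms of $\psi(E_*)$, and let $\delta\doteq d_nu^{p-1}$ be the leading term of $\psi(x)$. All of these are permanent cycles.

The map $\HH^{\mathrm{odd}}(C;E_*)\to E_*/J$ sends $c_j$ to $\pm x_j$ and kills longer products of the $c_j$. By \eqref{eq:ell} and Proposition \ref{prop:gens}, the coefficient of $c_j$ in $y_i$ is therefore a unit exactly when $j=i$. So the $y_i$ are exterior generators. Likewise $z_1,\dots,z_{n-1}$ minimally generate the maximal graded ideal of $\Pi$, and $z_n$ is a unit. This gives the stated $E_2$ page.

Suppose inductively that
\[
E_{q_i+1}=\Pi/(z_1,\dots,z_{i-1})\otimes\Lambda[y_i,\dots,y_n]\otimes\F_p[u^{\pm p^{i-1}}].
\]
The differential on $u^{p^{i-1}}$ leaves
\begin{equation}\label{eq:page}
\Pi/(z_1,\dots,z_{i-1})\otimes\Lambda[u^{(p-1)p^{i-1}}y_i,\,y_{i+1},\dots,y_n]\otimes\F_p[u^{\pm p^i}].
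\end{equation}
By Lemma \ref{lem:kudo}(2), the first exterior generator survives until $d_{(p-1)q_i+1}$ takes it to the nonzerodivisor $z_i$. The other generators survive to $E_{q_{i+1}+1}$, and $q_{i+1}>(p-1)q_i$. This completes the induction. For $i=n$ the resulting page is zero.
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem \ref{thm:period}]
A unit of $\pi_*E^{hC}$ gives an invertible permanent cycle in $\HH^0(C;E_*)$. Modulo $(y_1,\dots,y_n,z_1,\dots,z_{n-1})$ it is a scalar multiple of $\delta^eu^{-(p-1)e}$, where $-2pe$ is its degree. By \eqref{eq:page} with $i=n$, we have $p^n\mid e$. So the degree of a unit of $\pi_*E^{hG}$ is divisible by $2p^{n+1}$. If $C$ is the Sylow subgroup of $G$, then $G/C$ acts faithfully on $\Lie\Gamma$, so the degree is also divisible by $2|G/C|$.
\end{proof}

\section{Gap theorem}\label{sec:gap}

In this section $p=n=3$, $G=C_9$, and $\Gb=G/C$. We now let $F^t=(\tau_{\geq t}E)^{tC}$ for even $t$, regarded as a spectrum with $\Gb$-action. A truncation of $F$ will play the role that the slice filtration plays in \cite{HHR16}. We use the Tate orbit lemma \cite[Lemma I.2.1]{NS}: if a spectrum $Y$ with $G$-action is bounded below, then $(Y_{hC})^{t\Gb}=0$.

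\begin{lemma}\label{lem:trunc}
We have $\pi_sF^t=0$ for $t/3-3\leq s<t/3-1$. The spectra $\Psi^t=\tau_{\geq t/3-1}F^t$ form a homotopy commutative ring in filtered spectra with $\Gb$-action, and $\gr^t\Psi\simeq\tau_{\geq t/3-1}\gr^tF$.
\end{lemma}
\begin{proof}
Define the \emph{excess} of a class in $\pi_s\gr^tF$ to be $s-t/3$. Elements of $\Pi$ have excess $0$, each $y_i$ has excess $-1/3$, and $u$ has excess $2$. There are only three $y_i$. So monomials in which $u$ has nonnegative exponent have excess at least $-1$, and all others have excess at most $-2$. Every differential in Theorem \ref{thm:diff} preserves these two ranges.

Let $0\neq\alpha\in\pi_sF^t$. By Lemma \ref{lem:nil}, there is a largest $t'\geq t$ such that $\alpha$ lifts to $F^{t'}$. The leading term of a lift is a nonzero permanent cycle, so it is hit by a differential from some $\pi_{s+1}\gr^{t''}F$. Maximality of $t'$ forces $t''<t$. In the upper range we get $s\geq t'/3-1\geq t/3-1$. In the lower range we get $s+1\leq t''/3-2$, so $s<t/3-3$. This proves the first statement.

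It follows that $\Psi^t=\tau_{\geq t/3-3}F^t$ as well. The twofold and threefold Day convolutions of $\Psi$ are $(t/3-3)$-connective in filtration $t$, so their maps to $F$ lift uniquely to $\Psi$. This gives the ring structure. Finally, put $c=t/3-1$. The spectrum $F^{t+2}$ has no homotopy in $[c-4/3,\,c+2/3)$. So $\tau_{\geq c}F^{t+2}=\Psi^{t+2}$, and $\tau_{\geq c}$ preserves the cofiber sequence $F^{t+2}\to F^t\to\gr^tF$.
\end{proof}

Put $\mathcal T^t=(\Psi^t)^{t\Gb}$. We give the bidegree of a class in $\pi_s\gr^t\mathcal T$ as $(s,t)$.

\begin{lemma}\label{lem:top}
We have
\[
\pi_*\gr\mathcal T=\kk[\bar\Delta^{\pm1},v^{\pm1}]\otimes\Lambda[\bar c],\qquad|\bar\Delta|=(-2,-18),\quad|\bar c|=(-1,-6),\quad|v|=(2,0).
\]
The subring $\kk[\bar\Delta^{\pm1}]\otimes\Lambda[\bar c]$ consists of permanent cycles. The maps $\pi_*\mathcal T^{t+36}\to\pi_*\mathcal T^t$ are zero.
\end{lemma}
\begin{proof}
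Let $\rho$ be the real regular representation of $\Gb$. For $w\in\pi_jE$, applying $(-)^{tC}$ to $N_1^G(w)$ gives a $\Gb$-map $S^{j\rho}\to F^{9j}$. It lifts uniquely to $\Psi^{9j}$, and so defines a class in $\pi_j\mathcal T^{9j}$, multiplicatively in $w$. The element $x$ gives $\bar\Delta$, and Teichm\"uller representatives give the scalars. The unit $a\in\pi_4E$ of Lemma \ref{lem:nil} gives an invertible class in $\pi_4\mathcal T^{36}$. Its image in $\mathcal T^0$ is the image of $\varphi(a)=0$ under the map $U^0\to\mathcal T^0$ induced by $\tau_{\geq0}E^{hC}\to\Psi^0$. This proves the last statement.

Now use the generators $d_j,c_j$ of $\HH^*(C;E_*)$ associated with $x,\gamma x,\gamma^2x$, where $\gamma$ generates $G$. They are permuted by $\Gb$. The class $c_1u$ has excess $-1/3$, so it is a $\Pi$-linear combination of the $y_i$, and it lifts to $\pi_{-1}F^{-2}$. Represent a lift by a Borel $C$-map $\Sigma^{-1}S^{-r\lambda}\to\tau_{\geq-2}E$, with $\lambda$ a faithful character and $r$ large. Applying $N_C^G$ and then $(-)^{tC}$ gives a $\Gb$-map $S^{-\rho}\to F^{-6}$, whose underlying class has leading term a unit multiple of $c_1c_2c_3u^3$. It lifts to $\Psi^{-6}=\tau_{\geq-3}F^{-6}$ and defines the permanent cycle $\bar c$.

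Multiplying these maps gives
\begin{equation}\label{eq:compare}
\bigoplus_{j\in\Z,\ \epsilon\in\{0,1\}}S^{-(2j+\epsilon)\rho}\wedge\tau_{\geq0}(H\W^{tC})\to\gr\Psi,
\end{equation}
with at most one summand in each filtration. By Lemma \ref{lem:trunc}, $\pi_*\gr\Psi$ is the polynomial ring on $u$ over the localized and completed algebra $\kk[d_ju^2]\otimes\Lambda[c_ju]$. Before completion, $\Gb$ freely permutes the monomials outside the image of \eqref{eq:compare}. Completion does not change the Tate cohomology of $\Gb$: as in Proposition \ref{prop:complete} it is a flat base change, and the ideal of invariants at which we complete consists of traces.

So \eqref{eq:compare} is an isomorphism on $\HH^*(\Gb;\pi_*)$. Both sides are bounded below in each filtration, so it becomes an equivalence after applying $(-)^{t\Gb}$ \cite[Lemma I.2.6]{NS}. The Tate orbit lemma identifies $(\tau_{\geq0}H\W^{tC})^{t\Gb}$ with $H\W^{t\Gb}$, whose homotopy ring is $\kk[v^{\pm1}]$.
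\end{proof}

\begin{proposition}\label{prop:vanish}
We have $\pi_{-2}\mathcal T^0=0$.
\end{proposition}
\begin{proof}
In the spectral sequence of $\mathcal T$, a differential from an even stem raises $t$ by a number congruent to $12$ modulo $18$. One from an odd stem raises $t$ by a number congruent to $6$. By Lemma \ref{lem:top}, the class $1$ is hit by a differential raising $t$ by at most $36$, and hence by at most $24$. Every generator other than $v^{\pm1}$ is a permanent cycle. So $v$ supports a differential raising $t$ by at most $24$. The first differential therefore raises $t$ by $12$, and takes $v$ to a nonzero multiple of $\bar\Delta^{-1}\bar c$.

In stem $-2$ and filtration $0\leq t<36$, the only classes are the scalar multiples of $v^{-1}$ and $\bar\Delta^{-1}v^{-2}$. The nonzero ones support this differential. So every element of $\pi_{-2}\mathcal T^0$ lifts to $\mathcal T^{36}$, and is zero by Lemma \ref{lem:top}.
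\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $Y=(\tau_{\geq0}E)^{hC}$. Since $\pi_{-2}(\tau_{\leq-2}E)^{hG}=(\pi_{-2}E)^G$, the kernel of $\pi_{-2}E^{hG}\to\pi_{-2}E$ is a quotient of $\pi_{-2}Y^{h\Gb}$.

The fiber $(\tau_{\geq0}E)_{hC}$ of $Y\to F^0$ is connective, so Lemma \ref{lem:trunc} gives $\pi_{-2}Y=\pi_{-2}F^0=0$. Hence $\pi_{-2}Y^{h\Gb}$ is a quotient of
\[
\pi_{-2}(\tau_{\geq-1}Y)^{h\Gb}\cong\pi_{-2}(\tau_{\geq-1}Y)^{t\Gb}.
\]
Apply the Tate orbit lemma to the cofiber sequence $(\tau_{\geq0}E)_{hC}\to\tau_{\geq-1}Y\to\Psi^0$. It identifies the last group with $\pi_{-2}\mathcal T^0$, which vanishes by Proposition \ref{prop:vanish}.
\end{proof}

\begin{thebibliography}{BMMS86}

\bibitem[BC20]{BC} P.~Bhattacharya and H.~Chatham, \emph{On the EO-orientability of vector bundles}, arXiv:2003.03795.

\bibitem[BHSZ21]{BHSZ} A.~Beaudry, M.~A. Hill, X.~D. Shi, and M.~Zeng, \emph{Models of Lubin--Tate spectra via Real bordism theory}, Adv. Math. 392 (2021).

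\bibitem[BMMS86]{BMMS} R.~R. Bruner, J.~P. May, J.~E. McClure, and M.~Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.

\bibitem[BR25]{BR} E.~Belmont and R.~Ray, \emph{Towards the $p=3$ Kervaire invariant problem: the $E_2$-page for the homotopy fixed points spectral sequence computing $\pi_*(E_6^{hC_9})$}, arXiv:2507.10157.

\bibitem[DHL+25]{DHL} Z.~Duan, M.~A. Hill, G.~Li, Y.~Liu, X.~D. Shi, G.~Wang, and Z.~Xu, \emph{Periodicity and finite complexity in higher real $K$-theories}, arXiv:2512.01161.

\bibitem[Dri74]{Dr} V.~G. Drinfeld, \emph{Elliptic modules}, Math. USSR-Sb. 23 (1974), 561--592.

\bibitem[Hah16]{Hahn} J.~Hahn, \emph{On the Bousfield classes of $H_\infty$-ring spectra}, preprint, 2016.

\bibitem[HG94]{GH} M.~J. Hopkins and B.~H. Gross, \emph{Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158 (1994), 23--88.

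\bibitem[HHR11]{HHR11} M.~A. Hill, M.~J. Hopkins, and D.~C. Ravenel, \emph{On the $3$-primary Arf--Kervaire invariant problem}, unpublished note, 2011.

\bibitem[HHR16]{HHR16} M.~A. Hill, M.~J. Hopkins, and D.~C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016), 1--262.

\bibitem[Hil07]{Hill} M.~A. Hill, report on joint work with M.~J. Hopkins and D.~C. Ravenel on the spectra $EO_n$, 2007.

\bibitem[Mes72]{Me} W.~Messing, \emph{The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. 264, Springer, 1972.

\bibitem[Nav10]{Nave} L.~S. Nave, \emph{The Smith--Toda complex $V((p+1)/2)$ does not exist}, Ann. of Math. 171 (2010), 491--509.

\bibitem[NS18]{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018), 203--409.

\bibitem[Ope26]{Ope} OpenAI, \emph{The Kervaire invariant problem at the prime three}, preprint, September 24, 2026, \url{https://github.com/openai/math}.

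\bibitem[Rav78]{Ra78} D.~C. Ravenel, \emph{The non-existence of odd primary Arf invariant elements in stable homotopy}, Math. Proc. Cambridge Philos. Soc. 83 (1978), 429--443.

\bibitem[Rav23]{Ra23} D.~C. Ravenel, \emph{Hiking in the Alps: $C_p$-fixed points of Lubin--Tate spectra}, lecture slides, Northwestern University, March 2023.

\bibitem[Ray25]{Ray25} R.~Ray, \emph{Tiny and unique: the Lubin--Tate action at height $p-1$ from the minimal curve with its symmetries}, arXiv:2509.23428.

\bibitem[Ray26]{Ray26} R.~Ray, \emph{Only the gauge grows: the Lubin--Tate action at height $p^{k-1}(p-1)$ via surgeries on curves}, manuscript cited in \cite{Ray25}.

\end{thebibliography}

\end{document}
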